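# The Optimal Leakage Resilience of Correlated Randomness for Oblivious Transfer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two users hold correlated $n$-bit shares, and either of them may have learned $t$ arbitrary bits about the other's share. We determine, up to constant factors, how small $n-t$ can be if they are still to obtain $m$ oblivious transfers with small constant error. The answer is $n-t=\Theta(\sqrt{nm})$. The best earlier constructions required $t<n/2$. In particular, for every $\gamma>0$ we give an explicit correlation that yields $\Omega(\gamma^2n)$ oblivious transfers, with exponentially small error, after a leak of $(1-\gamma)n$ bits. The matching impossibility result holds for all correlations and all protocols. It rests on the monotonicity of the tension region.

## I. Introduction

Oblivious transfer (OT) suffices for information theoretically secure two-party computation [3], and it can be prepared in advance as correlated randomness [4]. Stored randomness may leak, however. For a shared key, the remedy is privacy amplification [5], which recovers about $n-t$ secret bits from an $n$-bit key after any $t$-bit leak. The corresponding task for OT is harder, because the user who holds the leaked information takes part in the repair.

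Ishai, Kushilevitz, Ostrovsky and Sahai [6] introduced *correlation extractors* for this task. They recovered $\Omega(n)$ OTs from $n$-bit shares when the leaked fraction $t/n$ is a small constant. Gupta, Ishai, Maji and Sahai [7] showed that stored OTs tolerate every fraction below $1/4$, which is optimal for that correlation [8]. They also found that the choice of correlation matters: shares of an inner product yield one OT at every fraction below $1/2$. Block, Maji and Nguyen [9] raised the yield at such fractions to $n^{1-o(1)}$ and proved that inner products cannot go beyond $1/2$. Block, Gupta, Maji and Nguyen [10] raised the yield to $\Theta(n)$.

To our knowledge, $1/2$ has remained the best fraction for any correlation, even for producing a single OT. The impossibility results above concern particular correlations. This leaves open how much leakage the best correlation can tolerate. We show that the fraction can tend to one, and we find the order of the optimal trade-off between leakage and yield.

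Our impossibility proof uses the *tension region* $\mathfrak T(X;Y)$ of [2]. This is the set of triples that dominate

$$\big(I(Y;Q|X),\ I(X;Q|Y),\ I(X;Y|Q)\big)$$

for some auxiliary random variable $Q$. Rao and Prabhakaran [1] bounded the OT capacity of a channel by following this region through a protocol. Discussion cannot create tension, auxiliary variables can be combined one step at a time, and the OT output needs a definite amount of tension.

We apply this idea with a different reading of the coordinates. The first two are the amounts of leakage that Alice and Bob need in order to learn $Q$. We let $Q$ consist of repeated simulated runs of the extractor on the same shares. Each run adds $O(n-t)$ to the first two coordinates and removes $\Omega(m)$ from the third, which starts at $O(n-t)$. Security lets this continue until the first two coordinates are of order $t$. Hence $(n-t)^2=\Omega(mt)$.

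Our construction stores many short inner products, all derived from one long secret per user through a list-recoverable code. After the leak, the users pick a few of them at random.

## II. Problem Statement

A *correlation with $n$-bit shares* is a pair $(X,Y)$ of random variables in $\{0,1\}^n$. Alice holds $X$ and Bob holds $Y$. They have private randomness and take turns sending messages over a noiseless channel, with transcript $F=(F_1,F_2,\dots)$. The number of rounds and the alphabets are finite but otherwise unrestricted. A user's *view* consists of that user's share, that user's private randomness, and $F$. As in [6], [7], [9], [10], the users are honest-but-curious.

Alice outputs $S=(A,U)$ and Bob outputs $T=(B,V)$, where $A,U,B,V\in\mathbb F_2^m$. We write OT in its symmetric form [11],

$$U+V=A\circ B, \tag{1}$$

where $\circ$ is the coordinatewise product. In position $j$, Alice's two bits are $U_j$ and $U_j+A_j$. Bob chooses $B_j$ and receives $V_j$.

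Call $A$ *$\epsilon$-uniform given $Z$* if $(A,Z)$ is within total variation distance $\epsilon$ of $(A^\circ,Z)$, where $A^\circ$ is uniform and independent of $Z$. Processing $Z$ preserves this property. Moving the joint law by a distance $\delta$ increases $\epsilon$ by at most $2\delta$. Logarithms are to base 2.

**Definition 1.** For $0\le t\le n$ and $m\ge1$, a protocol is an *$(n,m,t,\epsilon)$ extractor* for $(X,Y)$ if (1) holds with probability at least $1-\epsilon$ and, for every function $\psi:\{0,1\}^{2n}\to\{0,1\}^t$,

- $B$ is $\epsilon$-uniform given Alice's view and $\psi(X,Y)$;
- $A$ is $\epsilon$-uniform given Bob's view and $\psi(X,Y)$.

By averaging, the privacy conditions also hold when $\psi$ is selected by independent randomness known to the adversary. Simulation-based security implies these conditions, up to a factor of 2 in $\epsilon$. Conversely, the standard re-randomization of [4] turns such outputs into simulation-secure OTs.

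**Definition 2.** The *optimal leakage resilience* $t^*(n,m,\epsilon)$ is the largest $t$ for which some correlation has an $(n,m,t,\epsilon)$ extractor.

We prove the following two bounds.

**Theorem 1.** *If a correlation has an $(n,m,t,\epsilon)$ extractor with $\epsilon\le2^{-15}$, then*

$$t\le n-\frac{\sqrt{nm}}{105}+13 .$$

**Theorem 2.** *There is an absolute constant $C$ such that, whenever $0<\epsilon\le 1/2$ and*

$$0\le t\le n-C\sqrt{n\,(m+\log(1/\epsilon))},$$

*some correlation has a constant-round $(n,m,t,\epsilon)$ extractor. Moreover, for each fixed $\gamma\in(0,1)$ and all large $n$, the parameters*

$$t=\lfloor(1-\gamma)n\rfloor,\qquad m=\Omega(\gamma^2n),\qquad \epsilon=2^{-\Omega(\gamma^2n)}$$

*are achieved by an explicit correlation whose sampler and extractor run in polynomial time. The implied constants are absolute.*

Thus, for $2^{-15m}\le\epsilon\le2^{-15}$, $m\le n/(16C^2)$ and large $n$,

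$$t^*(n,m,\epsilon)=n-\Theta(\sqrt{nm}).$$

The constructions of [7], [9], [10] correspond to $\gamma>1/2$. Theorem 2 covers every $\gamma>0$, and Theorem 1 shows that its dependence on $\gamma$ is optimal.

## III. Proof of Theorem 1

Fix an $(n,m,t,\epsilon)$ extractor with $\epsilon\le2^{-15}$. Put $\delta=1/500$ and $g=n-t+13$. Let $P$ be the law of $(X,Y,F,S,T)$. Since the users' private random strings are independent,

$$P_{FTS|XY}=\prod_{i\text{ Alice's}}P_{F_i|XF^{i-1}}\prod_{i\text{ Bob's}}P_{F_i|YF^{i-1}}\cdot P_{T|YF}\,P_{S|XF}. \tag{2}$$

Each share must remain hard to guess at the end of the protocol, since otherwise a leaked hash would identify it. The next lemma makes this precise. All lemmas are proved in the appendix.

**Lemma 1.** *Let $\mathcal G$ be the event that (1) holds, $P(X|Y,F)<2^{12-t}$, and $P(Y|X,F)<2^{12-t}$. Then $P(\mathcal G)\ge1-\delta$.*

The complement of $\mathcal G$ could contribute $\delta n$ to an entropy, which may far exceed $g$. We therefore change measure, in the manner of Tyagi and Watanabe [12], to $\tilde P=P(\cdot\,|\mathcal G)$. This law is within distance $\delta$ of $P$, and

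$$D(\tilde P\|P)\le\log\frac1{1-\delta}\le2\delta. \tag{3}$$

For the rest of this section, all information quantities refer to $\tilde P$. Let $Q$ be any finite random variable jointly distributed with $(X,Y)$. We attach it to the execution so that $Q-(X,Y)-(F,S,T)$ is a Markov chain. We will establish four properties.

**(a)** $I(X;Y)\le g$, and both $I(X;FT|Y)$ and $I(Y;FT|X)$ are at most $g+2m$.

So the initial dependence is small, and one run of the protocol is cheap to leak.

**(b)** $I(X;Y|QFT)\le I(X;Y|Q)-I(S;T|QF)+2\delta$.

This is the monotonicity property, with a correction for the change of measure.

**(c)** Suppose that $Q$ is constant, or that $I(Y;Q|X),\,I(X;Q|Y)\le s$ with $2s+5\le\delta t$. Then $B$ is $5\delta$-uniform given $(Q,F,S)$, and $A$ is $5\delta$-uniform given $(Q,F,T)$.

So the outputs remain private when a cheap auxiliary variable is made public.

**(d)** Under the hypothesis of (c), $I(S;T|QF)\ge m/2+2\delta$.

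So private OT outputs account for a definite amount of dependence.

We first derive the theorem. Suppose $Q$ witnesses $(s,s,z)\in\mathfrak T(X;Y)$ and satisfies the hypothesis of (c). Let $Q'=(Q,F,T)$. The Markov chain and (a) give

$$I(X;Q'|Y)\le I(X;Q|Y)+I(XQ;FT|Y)\le s+g+2m,$$

and the same bound holds for $I(Y;Q'|X)$. With (b) and (d), this shows that $Q'$ witnesses

$$(s+g+2m,\ s+g+2m,\ z-m/2)\in\mathfrak T(X;Y). \tag{4}$$

The step can be repeated by attaching $Q'$ to a new execution that is conditionally independent of it given $(X,Y)$.

Start with constant $Q$, which witnesses $(0,0,g)$. The third coordinate is never negative, so the first step gives $m\le2g$. Each step therefore adds at most $5g$ to $s$. After $j\ge1$ steps, another is allowed if $10gj+5\le t/500$. As $g\ge13$, this holds whenever $j\le t/(5500g)$. We can thus take at least $t/(5500g)$ steps, and so

$$g\ge\frac m2\cdot\frac{t}{5500g}.$$

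Hence $mt\le11000g^2$. Also $m(n-t)\le2g^2$. Adding these gives $nm\le11002g^2<(105g)^2$, which is the theorem.

We now prove (a)–(d).

**(a)** By the definition of $\mathcal G$ and by (3),

$$H(X|YF)=\mathbb E_{\tilde P}\big[-\log P(X|Y,F)\big]-D\big(\tilde P_{X|YF}\,\|\,P_{X|YF}\,\big|\,\tilde P_{YF}\big)\ge t-13 .$$

So $I(X;YF)\le g$, and likewise $I(Y;XF)\le g$. The claim follows because $T$ has $2m$ bits.

**(b)** By the Markov chain and (3), the conditional divergence of $\tilde P_{FTS|XYQ}$ from the kernel (2) is at most $2\delta$. Expand it by the chain rule in the order $F_1,F_2,\dots,T,S$. The divergence from a kernel that ignores some variables is at least the conditional mutual information with those variables. Therefore

$$\sum_{i\text{ Alice's}}I(F_i;Y|XQF^{i-1})+\sum_{i\text{ Bob's}}I(F_i;X|YQF^{i-1})+I(T;X|YQF)+I(S;T|XQF)\le2\delta. \tag{5}$$

For any random variables $M$ and $W$,

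$$I(X;Y|WM)=I(X;Y|W)+I(M;X|YW)-I(M;X|W).$$

Apply this identity to Bob's messages and its mirror image to Alice's, dropping the negative terms. Then apply it to $M=T$, keeping the negative term and using

$$I(T;X|QF)\ge I(S;T|QF)-I(S;T|XQF).$$

The extra positive terms that accumulate are exactly those in (5).

**(c)** If $Q$ is constant, the claim follows from privacy, since $\epsilon+2\delta\le5\delta$. Otherwise we use the conditional strong functional representation lemma of Li and El Gamal [13]. It gives a random variable $R$, independent of $(X,Y)$, such that $Q=\varphi(X,Y,R)$ and

$$H(Q|XR)\le I(Y;Q|X)+\log\big(I(Y;Q|X)+1\big)+4\le2s+5 .$$

Take $R$ independent of the entire execution, under both $P$ and $\tilde P$.

Given $(X,R)$, list the values of $Q$ whose conditional probability under $\tilde P$ is at least $2^{-t}$. The list has at most $2^t$ entries. By Markov's inequality, it contains $Q$ except with $\tilde P$-probability $(2s+5)/t\le\delta$. Let $\psi_R(X,Y)$ be the position of $\varphi(X,Y,R)$ in the list, or a default value if there is no such position. This is a $t$-bit leak from which Alice decodes an estimate $\hat Q$.

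Under $P$, privacy makes $B$ $\epsilon$-uniform given $(\hat Q,F,S)$. Passing to $\tilde P$ costs $2\delta$, and replacing $\hat Q$ by $Q$ costs another $2\delta$. The total is at most $5\delta$. The argument for $A$ is symmetric.

**(d)** Relation (1) holds surely under $\tilde P$. Apply the following lemma with $W=(Q,F)$, and note that $0.96m-0.23\ge m/2+2\delta$.

**Lemma 2.** *Suppose (1) holds surely, $B$ is $0.01$-uniform given $(W,S)$, and $A$ is $0.01$-uniform given $(W,T)$. Then $I(S;T|W)\ge0.96m-0.23$.*

This proves Theorem 1. ∎

## IV. Proof of Theorem 2

We convert heavily leaked shares into slightly leaked OTs, and then apply the following known result.

**Fact** ([6]; with two messages, [10]). *There are constants $\alpha\in(0,1)$ and $r_0$ such that, for $r\ge r_0$, the correlation of $r$ independent uniformly random OTs has a constant-round, polynomial-time $(2r,\lceil\alpha r\rceil,\lceil\alpha r\rceil,2^{-\alpha r})$ extractor.*

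Fix $\beta=\alpha/4$ and $\eta=(\beta/4)^4/2$. Fix $L_0\ge16/\eta$ such that $2^{1/4-L_0/32}\le\beta/2$. All of these are absolute constants.

Consider a map $\Phi=(\Phi_1,\dots,\Phi_N):\{0,1\}^k\to(\mathbb F_2^L)^N$ and lists $\mathcal L_1,\dots,\mathcal L_N\subseteq\mathbb F_2^L$, each of size at most $2^{3L/4}$. The lists *capture* $x$ if $\Phi_i(x)\in\mathcal L_i$ for at least $\eta N$ indices $i$. Call $\Phi$ an *$(\eta,\Lambda)$ code* if no such lists capture more than $\Lambda$ inputs. This is list recovery, whose connection with randomness condensers is well known [15]. The property is preserved when some input bits are fixed.

**Lemma 3.** *(i) For any $\eta\in(0,1)$, $L\ge8/\eta$ and $n\ge 1$, there is an $(\eta,N2^L)$ code on $\{0,1\}^n$ with $N=\lceil8(n+1)/(\eta L)\rceil$.*

*(ii) For fixed $L\ge16/\eta$ and all large $n$, there is an $(\eta,\Lambda)$ code on $\{0,1\}^n$, computable in polynomial time, with $N+\log\Lambda=O(n/L)$. The implied constant depends only on $\eta$.*

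**The correlation.** Let $L=2\ell+1\ge L_0$. Take a code from Lemma 3 and restrict it to $k=n-N$ input bits. Draw $x,y\in\{0,1\}^k$ and $a\in\mathbb F_2^N$ independently and uniformly, and set

$$b_i=a_i+\langle\Phi_i(x),\Phi_i(y)\rangle,\qquad i=1,\dots,N.$$

The shares are $X=(x,a)$ and $Y=(y,b)$. We will choose $L$ and $r\ge r_0$ so that

$$n-t\ \ge\ N+r(L+1)+\log(\Lambda/\eta). \tag{6}$$

**Stage 1.** The users reduce $r$ randomly chosen inner products to single products. The reduction is a variant of the one in [7], [9]. Split each vector $p\in\mathbb F_2^L$ as $(p',p^0,p'')$, with parts of lengths $\ell,1,\ell$. The following steps run in parallel for $j=1,\dots,r$, with independent randomness.

1. Bob draws a *seed* $(i_j,G_j)$, consisting of a uniform index in $\{1,\dots,N\}$ and a uniform invertible $L\times L$ binary matrix. He also draws a uniform bit $\bar B_j$. He computes $q_j=(G_j^{-1})^{\mathsf T}\Phi_{i_j}(y)$ and sends the seed, $q_j''$, and $d_j=q_j^0+\bar B_j$.

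2. Alice draws uniform bits $\bar A_j,\bar U_j$ and computes $p_j=G_j\Phi_{i_j}(x)$. She sends $p_j'$ together with
$$e_j=p_j^0+\bar A_j,\qquad f_j=\bar U_j+a_{i_j}+\langle p_j'',q_j''\rangle+p_j^0d_j .$$

3. Bob sets $\bar V_j=f_j+b_{i_j}+\langle p_j',q_j'\rangle+e_j\bar B_j$.

**Stage 2.** The users run the extractor of the Fact on $\bar S=(\bar A,\bar U)$ and $\bar T=(\bar B,\bar V)$, with fresh randomness.

Fix a leakage function. Let $Z$ be Bob's view of Stage 1 together with the leak. Under (6), the following properties hold, as do the mirror images of (b) and (c) for Alice.

**(a)** $(\bar S,\bar T)$ is distributed exactly as $r$ independent uniformly random OTs.

**(b)** The probability of guessing $\bar A$ from $Z$ is at most $2^{1-r}(1+\beta)^r$.

**(c)** The variable $Z$ can be generated from $\bar T$, independent randomness $R$, and an $\lceil\alpha r\rceil$-bit leak $\psi_R(\bar S,\bar T)$. The error in its joint law with $(\bar S,\bar T)$ is at most $2^{1-\alpha r/2}$.

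Stage 2 depends on Stage 1 only through $(\bar S,\bar T)$. Hence (a), (c) and the Fact show that the protocol produces at least $\alpha r$ OTs with error at most

$$2^{-\alpha r}+2\cdot2^{1-\alpha r/2}\le5\cdot2^{-\alpha r/2}.$$

Surplus OTs can be discarded.

For the first assertion of the theorem, take $r=\lceil C_1(m+\log(1/\epsilon))\rceil$. Choose the absolute constant $C_1$ so that $r\ge r_0$, $\alpha r\ge m$ and $5\cdot2^{-\alpha r/2}\le\epsilon$. For large $C$, the hypothesis of the theorem implies $r\le n$. Let $L$ be the least odd integer that is at least $\max(L_0,\sqrt{n/r})$, and use Lemma 3(i). Every term on the right of (6) is then $O(\sqrt{nr})$, so (6) holds when $C$ is large enough.

For the second assertion, use Lemma 3(ii). An odd $L=\Theta(1/\gamma)$ makes $N+\log(\Lambda/\eta)\le\gamma n/2$ for large $n$. Then $r=\lfloor\gamma n/(2L+2)\rfloor=\Theta(\gamma^2n)$ satisfies (6).

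We now prove (a)–(c).

**(a)** Since $\langle p_j,q_j\rangle=a_{i_j}+b_{i_j}$,

$$\bar V_j=\bar U_j+p_j^0q_j^0+p_j^0d_j+e_j\bar B_j=\bar U_j+\bar A_j\bar B_j .$$

The strings $\bar A,\bar U,\bar B$ are independent and uniform by construction.

**(b)** Condition on Bob's share $(y,b)$. Then $x$ is uniform and determines $a$, so the leak is a function of $x$. The string $\bar B$ and the masked strings $e,f$ are jointly uniform and independent of the shares and seeds. Guessing $\bar A=e+p^0$ therefore amounts to guessing $p^0=(p_1^0,\dots,p_r^0)$, and the following lemma applies.

**Lemma 4.** *Assume (6). Let $x$ be uniform on $\{0,1\}^k$ and let $\psi(x)$ have $t$ bits. The probability of guessing $p^0$ from $\psi(x)$, the seeds, and $p_1',\dots,p_r'$ is at most $2^{1-r}(1+\beta)^r$.*

The lemma also bounds Alice's chance of guessing $\bar B=d+q^0$. Indeed, $(G_j^{-1})^{\mathsf T}$ is uniform as well, and $q_j''$ takes the role of $p_j'$.

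**(c)** We use rejection sampling, as in the simulation of noisy leakage by bounded leakage [17]. For each value $\tau$ of $\bar T$, define

$$\omega_\tau(z)=\max_u\Pr[Z=z\mid\bar A=u,\bar T=\tau],\qquad \kappa_\tau=\sum_z\omega_\tau(z).$$

The string $\bar A$ is uniform and independent of $\bar T$, and $Z$ determines $\bar T$. So (b) gives

$$\mathbb E\,\kappa_{\bar T}=2^r\sum_z\max_u\Pr[Z=z,\bar A=u]\le2(1+\beta)^r .$$

Let $R$ contain, for each $\tau$, a sequence of independent candidates drawn from $\omega_\tau/\kappa_\tau$, along with uniform acceptance thresholds. Given $(\bar A,\bar T)=(u,\tau)$, accept a candidate $z$ with probability $\Pr[Z=z\mid u,\tau]/\omega_\tau(z)$. The first accepted candidate has the correct conditional law, and its index has mean $\kappa_\tau$. Since $(\bar A,\bar T)$ determines $\bar S$, the joint law with $(\bar S,\bar T)$ is also correct.

Let the leak be this index. By Markov's inequality, it fails to fit in $\lceil\alpha r\rceil$ bits with probability at most $2(1+\beta)^r2^{-\alpha r}\le2^{1-\alpha r/2}$. ∎

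## V. An Example

Suppose the shares consist of two independent pairs $(X_1,Y_1)$ and $(X_2,Y_2)$, each with $n/2$-bit shares. A leak of $n/2$ bits lets either user learn $Q=(X_1,Y_2)$. Given $Q$, the shares are independent, so OT is impossible. Such a correlation cannot pass the fraction $1/2$, whatever its two components are. Splitting attacks of this kind underlie the bounds in [8], [9].

Every correlation has an averaged version of this weakness. If a public fair coin decides whether $Q=X$ or $Q=Y$, we obtain

$$\big(H(Y|X)/2,\ H(X|Y)/2,\ 0\big)\in\mathfrak T(X;Y).$$

This attack leaks at most $n/2$ bits on average, but half of the time it leaks an entire share. Theorem 2 shows that it cannot in general be turned into an attack with about $n/2$ bits in the worst case. In particular, the hypothesis of property (c) in Section III could not be relaxed to $s\le t$.

## VI. Discussion

The results separate OT from secret keys. When a fraction $1-\gamma$ of the stored randomness leaks, a key retains about $\gamma n$ useful bits. The best correlation retains only $\Theta(\gamma^2n)$ OTs, and even one OT requires $n-t=\Omega(\sqrt n)$.

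We have not optimized the constants, and the exact trade-off curve remains unknown. When $\log(1/\epsilon)$ is much larger than $m$, Theorem 2 still applies, but we have not shown that its dependence on $\epsilon$ is optimal. For $m=o(n)$, the optimal order is reached with the non-explicit codes of Lemma 3(i). Finally, Stage 1 relies on honestly chosen seeds, so security against malicious users would need a further argument.

## References

[1] K. S. Rao and V. M. Prabhakaran, "A new upperbound for the oblivious transfer capacity of discrete memoryless channels," arXiv:1405.2049, 2014.

[2] V. M. Prabhakaran and M. M. Prabhakaran, "Assisted common information with an application to secure two-party sampling," *IEEE Trans. Inf. Theory*, 2014.

[3] J. Kilian, "Founding cryptography on oblivious transfer," STOC, 1988.

[4] D. Beaver, "Precomputing oblivious transfer," CRYPTO, 1995.

[5] C. H. Bennett, G. Brassard and J.-M. Robert, "Privacy amplification by public discussion," *SIAM J. Comput.*, 1988.

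[6] Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, "Extracting correlations," FOCS, 2009.

[7] D. Gupta, Y. Ishai, H. K. Maji and A. Sahai, "Secure computation from leaky correlated randomness," CRYPTO, 2015.

[8] Y. Ishai, H. K. Maji, A. Sahai and J. Wullschleger, "Single-use OT combiners with near-optimal resilience," ISIT, 2014.

[9] A. R. Block, H. K. Maji and H. H. Nguyen, "Secure computation based on leaky correlations: High resilience setting," CRYPTO, 2017.

[10] A. R. Block, D. Gupta, H. K. Maji and H. H. Nguyen, "Secure computation using leaky correlations (asymptotically optimal constructions)," TCC, 2018.

[11] S. Wolf and J. Wullschleger, "Oblivious transfer is symmetric," EUROCRYPT, 2006.

[12] H. Tyagi and S. Watanabe, "Strong converse using change of measure arguments," *IEEE Trans. Inf. Theory*, 2020.

[13] C. T. Li and A. El Gamal, "Strong functional representation lemma and applications to coding theorems," *IEEE Trans. Inf. Theory*, 2018.

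[14] N. Nisan and D. Zuckerman, "Randomness is linear in space," *J. Comput. Syst. Sci.*, 1996.

[15] V. Guruswami, C. Umans and S. Vadhan, "Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes," *J. ACM*, 2009.

[16] N. Alon, J. Edmonds and M. Luby, "Linear time erasure codes with nearly optimal recovery," FOCS, 1995.

[17] G. Brian, A. Faonio, M. Obremski, J. Ribeiro, M. Simkin, M. Skórski and D. Venturi, "The mother of all leakages: How to simulate noisy leakages via bounded leakage (almost) for free," EUROCRYPT, 2021.

[18] J. Justesen, "A class of constructive asymptotically good algebraic codes," *IEEE Trans. Inf. Theory*, 1972.

[19] S. Hoory, N. Linial and A. Wigderson, "Expander graphs and their applications," *Bull. Amer. Math. Soc.*, 2006.

## Appendix

**Proof of Lemma 1.** We work under $P$. We first show that $(X,F)$ nearly determines $A_1$.

Draw $S'=(A',U')$ from $P_{S|XF}$ with fresh randomness. By (2), $(S',T)$ has the same law as $(S,T)$. Hence

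$$U_1+A_1B_1=U_1'+A_1'B_1$$

except with probability $2\epsilon$. The pair $(S,S')$ is generated from Alice's view. By privacy, replacing $B_1$ with an independent uniform bit raises the failure probability to at most $3\epsilon$. When $A_1\ne A_1'$, the equation fails for one of the two values of that bit. So $P(A_1\ne A_1')\le6\epsilon$.

Now let Bob leak $\psi(X)$, where $\psi$ is a uniformly random function into $\{0,1\}^t$. After the protocol he lists all $x$ with $P(x|Y,F)\ge2^{12-t}$. There are at most $2^{t-12}$ of them. If some listed $\hat x$ has the leaked hash value, he guesses $A_1$ by sampling from $P_{S|XF}(\cdot|\hat x,F)$. Otherwise he tosses a coin.

The function $\psi$ is independent of the execution, so a listed value other than $X$ matches with probability at most $2^{-12}$. Let $\theta$ be the probability that $X$ is listed. Bob's guess is correct with probability at least

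$$\theta-6\epsilon+\frac{1-\theta}2-2^{-12}.$$

Privacy bounds this by $1/2+\epsilon$, so $\theta\le14\epsilon+2^{-11}$. The same argument applies with the users exchanged. Including the possible failure of (1), we get $1-P(\mathcal G)\le29\epsilon+2^{-10}<1/500$. ∎

**Proof of Lemma 2.** Let $H_2$ be the binary entropy function. If the laws of $(M,W)$ and $(M',W')$ are within distance $\nu\le1/2$, and $M,M'$ take values in $\mathcal M$, then

$$|H(M|W)-H(M'|W')|\le\nu\log|\mathcal M|+H_2(\nu). \tag{7}$$

To see this, couple the two pairs optimally and condition on whether they agree.

Put $\nu=0.01$. Replace $B$ by an independent uniform string and recompute $V$ from (1). This moves the joint law by at most $\nu$. Write $H^*$ for entropies under the new law.

We adapt the argument of [1, Lemma 4]. The values of $U+A\circ b$ at a string $b$ and at its complement together determine $S$. Averaging over $b$ gives

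$$2H^*(V|BW)\ge H^*(S|W)=H^*(V|BW)+H^*(A|TW).$$

Consequently $H^*(T|W)=m+H^*(V|BW)\ge m+H^*(A|TW)$.

The new law of $(A,T,W)$ is within $2\nu$ of a law in which $A$ is uniform and independent of $(T,W)$. By (7), $H^*(A|TW)\ge m-2\nu m-H_2(2\nu)$. Applying (7) again to return to the original law,

$$H(T|W)\ge2m-4\nu m-H_2(\nu)-H_2(2\nu)\ge1.96m-0.23 .$$

Finally, (1) gives $H(T|SW)\le H(B)\le m$. Subtracting proves the lemma. ∎

**Proof of Lemma 3.** (i) Choose $\Phi$ uniformly at random. Fixed lists capture each input independently, with probability at most

$$2^N2^{-\eta LN/4}\le2^{-\eta LN/8}\le2^{-n-1}.$$

Put $\Lambda=N2^L$. The probability that the lists capture more than $\Lambda$ inputs is at most $(2^n2^{-n-1})^{\Lambda+1}=2^{-\Lambda-1}$. There are at most $2^\Lambda$ choices of lists, so a suitable $\Phi$ exists.

(ii) We use the expander construction of Alon, Edmonds and Luby [16]. Encode $x$ with an explicit asymptotically good binary code [18]. Pad the codeword with zeros and cut it into $v=O(n/L^2)$ chunks of $L^2$ bits, with $v$ a perfect square. For large $n$, distinct inputs then differ in more than $\delta_0v$ chunks, where $\delta_0>0$ is absolute.

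Take a $\Delta$-regular multigraph on the $v$ chunk positions whose nontrivial normalized eigenvalues have absolute value at most $\lambda$, where $2\lambda^2/\eta\le\delta_0$. A power of the Margulis graph suffices [19], and $\Delta$ depends only on $\eta$.

At each vertex, encode the $\Delta$ neighbouring chunks with an $(\eta/2,\Lambda_0)$ code from part (i). This inner code has $\Delta L^2$ input bits, length $N_0=O(L)$, and $\log\Lambda_0=O(L)$. Its size does not depend on $n$, so it can be found by exhaustive search. Let $\Phi$ output all $N=vN_0=O(n/L)$ inner symbols.

Fix lists and an input $x$ that they capture. Let $\mathcal H$ be the set of vertices at which at least $\eta N_0/2$ inner symbols lie in their lists. Then $|\mathcal H|\ge\eta v/2$. By the expander mixing lemma, at most $\lambda^2v^2/|\mathcal H|\le\delta_0v$ positions have no neighbour in $\mathcal H$.

Thus $x$ is determined by $\mathcal H$ and the inner inputs at its vertices. Each of those inputs has at most $\Lambda_0$ possible values. So we may take $\Lambda=(2\Lambda_0)^v$, and $\log\Lambda=O(n/L)$. ∎

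**Proof of Lemma 4.** Let $\mathcal O$ denote the observer's information. For $J\subseteq\{1,\dots,r\}$, define

$$\xi_J=\mathbb E\,\Big|\,\mathbb E\big[(-1)^{\sum_{j\in J}p_j^0}\,\big|\,\mathcal O\big]\Big|.$$

By Fourier inversion, the guessing probability is at most $2^{-r}\sum_J\xi_J$. Since $\xi_\emptyset=1$, it suffices to prove

$$\xi_J\le\beta^{|J|}+2^{-r}\qquad\text{for }J\ne\emptyset. \tag{8}$$

By symmetry, take $J=\{1,\dots,s\}$. Fix the seeds outside $J$, and write $w_j=\Phi_{i_j}(x)$. Reveal $w_j$ to the observer for every $j\notin J$. By Jensen's inequality, this can only increase $\xi_J$.

*Step 1: the sampled blocks have high entropy.* We expose the blocks one at a time, in the spirit of the sampling argument of [14]. Let $\mathcal C_0$ be the set of inputs consistent with $\psi(x)$ and $(w_j)_{j\notin J}$. For $1\le j\le s$, let

$$\mathcal C_j=\{\tilde x\in\mathcal C_{j-1}:\Phi_{i_j}(\tilde x)=w_j\}.$$

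Given the history up to step $j-1$, the input $x$ is uniform on $\mathcal C_{j-1}$, and $i_j$ is uniform and independent of it. Call step $j$ *heavy* if $|\mathcal C_j|\ge2^{-3L/4}|\mathcal C_{j-1}|$.

Let $\mathcal L_i$ consist of the values that $\Phi_i$ takes on at least a $2^{-3L/4}$ fraction of $\mathcal C_{j-1}$. These lists have size at most $2^{3L/4}$, and step $j$ is heavy exactly when $w_j\in\mathcal L_{i_j}$. Suppose $|\mathcal C_{j-1}|\ge\Lambda/\eta$. Then $x$ is captured with probability at most $\eta$. If it is not captured, the step is heavy with probability at most $\eta$.

So, given any history, the event that step $j$ is heavy and $|\mathcal C_{j-1}|\ge\Lambda/\eta$ has probability at most $2\eta$. The probability that at least $s/4$ of these events occur is at most

$$2^s(2\eta)^{s/4}=(\beta/2)^s .$$

For fixed indices, the possible sets $\mathcal C_s$ partition $\{0,1\}^k$ into at most $2^{t+rL}$ cells. By (6) and $k=n-N$,

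$$\Pr\big[|\mathcal C_s|<\Lambda/\eta\big]\le2^{t+rL-k}\Lambda/\eta\le2^{-r}.$$

Outside these two events, at least $3s/4$ steps are not heavy, so $|\mathcal C_s|/|\mathcal C_0|\le2^{-9Ls/16}$. This ratio is the conditional probability of $w=(w_1,\dots,w_s)$ given $(\mathcal C_0,i_1,\dots,i_s)$.

Let $\mu$ be this conditional law with all atoms larger than $2^{-9Ls/16}$ removed. The expected mass removed is at most $(\beta/2)^s+2^{-r}$, and $\|\mu\|_2^2\le2^{-9Ls/16}$.

*Step 2: the parity is nearly unbiased.* Fix $(\mathcal C_0,i_1,\dots,i_s)$. The matrices $G_1,\dots,G_s$ are still independent and uniform. The contribution of $\mu$ to the bias is

$$\zeta=\mathbb E_G\sum_{\rho\in(\mathbb F_2^{\ell})^s}\Big|\sum_w\mu(w)\prod_{j=1}^s\mathbf 1\{(G_jw_j)'=\rho_j\}\,(-1)^{(G_jw_j)^0}\Big| .$$

By the Cauchy–Schwarz inequality,

$$\zeta^2\le2^{\ell s}\sum_{w,\tilde w}\mu(w)\mu(\tilde w)\prod_{j=1}^sK(w_j+\tilde w_j),\qquad K(u)=\mathbb E_G\big[\mathbf 1\{(Gu)'=0\}(-1)^{(Gu)^0}\big].$$

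Here $K(0)=1$. For $u\ne0$, the vector $Gu$ is uniform among nonzero vectors, so $K(u)=-1/(2^L-1)$. The symmetric matrix with entries $K(u+\tilde u)$ has absolute row sums equal to 2, and hence operator norm at most 2. Its $s$-fold tensor power has norm at most $2^s$. Therefore

$$\zeta\le\sqrt{2^{(\ell+1)s}\,2^{-9Ls/16}}=2^{(1/4-L/32)s}\le(\beta/2)^s .$$

Adding the removed mass gives $\xi_J\le2(\beta/2)^s+2^{-r}\le\beta^s+2^{-r}$, which is (8). ∎
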